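\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Piercing numbers of $d$-intervals]{The Tardos--Kaiser bound on piercing numbers of $d$-intervals is asymptotically sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

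\begin{abstract}
We construct finite families of pairwise intersecting $d$-intervals with piercing number $(1-o(1))d^2$. Thus the factor $d^2-d+1$ in the theorem of Tardos [\emph{Combinatorica} 15 (1995), 123--134] and Kaiser [\emph{Discrete Comput. Geom.} 18 (1997), 195--203], and in its colorful extension by Frick and Zerbib [\emph{Combinatorica} 39 (2019), 627--637], is asymptotically optimal, including the leading constant. We also prove, for $d\ge3$, the conjecture of Aharoni, Kaiser, and Zerbib that the weighted piercing number of a family of $d$-intervals is at most $d^2$ times its weighted matching number.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Gallai's theorem states that a finite family of compact intervals with no $k+1$ pairwise disjoint members can be pierced by $k$ points. Its extension to unions of intervals, studied by Gy\'arf\'as and Lehel~\cite{GL}, has become a standard example of the use of topology in combinatorics. A \emph{$d$-interval} is a nonempty subset of $\R$ that has at most $d$ components, each a compact interval. We regard a finite family $H$ of $d$-intervals as a hypergraph. Its \emph{matching number} $\nu(H)$ is the largest number of pairwise disjoint edges, and its \emph{piercing number} $\tau(H)$ is the least number of points needed to meet all edges.

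\begin{theorem}[Tardos~\cite{tardos}, Kaiser~\cite{kaiser}]\label{thm:TK}
Every hypergraph $H$ of $d$-intervals satisfies $\tau(H)\le(d^2-d+1)\nu(H)$.
\end{theorem}

Alon~\cite{alon} gave an elementary proof with the factor $2d^2$. Aharoni, Kaiser, and Zerbib~\cite{AKZ} derived Theorem~\ref{thm:TK} from Shapley's KKMS theorem~\cite{shapley}. Frick and Zerbib~\cite{FZ} strengthened it as follows: among any $k+1$ hypergraphs of $d$-intervals with piercing numbers greater than $k$ there is a rainbow matching of size at least $(k+1)/(d^2-d+1)$. We refer to~\cite{MZ} for a survey of this method.

In the KKMS proof one finds a position of the piercing points at which the gaps occupied by unpierced edges form a balanced hypergraph of rank at most $d$. A theorem of F\"uredi~\cite{furedi} then supplies a large matching. The second step is tight for projective planes, but this does not make Theorem~\ref{thm:TK} tight. In an intersecting example \emph{every} position of the points must leave an edge unpierced, and edges arising from unrelated positions must meet. Building on work of Sgall~\cite{sgall}, Matou\v{s}ek~\cite{matousek} constructed intersecting families with $\tau=\Omega(d^2/\log d)$, and his bounds are the ones quoted in~\cite{FZ,MZ,KS}. A set-pair system found recently by Pabbaraju~\cite{pabbaraju}, for a problem in query complexity, can be inserted into Matou\v{s}ek's scheme. It gives $\tau\ge cd^2$ for some constant $c>0$.

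In this paper we determine the asymptotic answer. Our main result is the following:

\begin{theorem}\label{thm:main}
For every $\eps>0$ and every sufficiently large $d$ there is a finite family $H$ of pairwise intersecting $d$-intervals with $\tau(H)>(1-\eps)d^2$.
\end{theorem}

Placing copies of $H$ side by side shows that the largest piercing number of a hypergraph of $d$-intervals with matching number $\nu$ is $(1-o(1))d^2\nu$ as $d\to\infty$, uniformly in~$\nu$. Taking all colors equal shows that the denominator in the theorem of Frick and Zerbib is asymptotically optimal as well.

For the proof we must assign to every set $S$ of roughly $d^2$ points a $d$-interval avoiding $S$, so that any two of these meet. We cut the line into cells and single out certain sets of cells, called bundles. Each edge has one of boundedly many types and is responsible for some of the bundles. It contains a whole cell from each of these, and for each edge of lower type it reaches into all cells of one bundle for which that edge is responsible. Either task takes about $d$ intervals, and the main point is that the same $d$ gaps of $S$ can perform both. They are selected by the semi-random method. A small portion of each task is left undone, and we complete it, at a cost proportional to that portion, with additional cells. The principle of putting a short interval of one edge inside a long interval of another comes from~\cite{matousek}, and the home cells of Section~\ref{sec:main} play the part of the buckets in~\cite{pabbaraju}.

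We complement Theorem~\ref{thm:main} with an upper bound for weighted hypergraphs. Given positive integer weights $w$ on the edges of $H$, let $\nu_w(H)$ be the largest weight of a matching. Let $\tau_w(H)$ be the least size of a multiset of points of which every edge $e$ contains at least~$w(e)$. Aharoni, Kaiser, and Zerbib~\cite{AKZ} proved that $\tau_w\le2d^2\nu_w$ and conjectured that the factor $2$ can be removed.

\begin{theorem}\label{thm:weighted}
Let $d\ge3$. Every weighted hypergraph $H$ of $d$-intervals satisfies $\tau_w(H)\le d^2\nu_w(H)$.
\end{theorem}

By Theorem~\ref{thm:main} this bound is asymptotically sharp too. Section~\ref{sec:round} contains the rounding lemma that selects the gaps, and Section~\ref{sec:bundles} constructs the bundles. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:weighted}, which is independent of the others, contains the proof of Theorem~\ref{thm:weighted}.

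\section{Rounding fractional coverings}\label{sec:round}

The \emph{codegree} of two distinct vertices of a hypergraph is the number of edges containing both. We will use the theorem of Pippenger and Spencer~\cite{PS} in the following form.

\begin{theorem}[Kahn~\cite{kahn}]\label{thm:kahn}
For every positive integer $z$ and every $\xi>0$ there is a $\delta>0$ such that the following holds for all sufficiently large $M$. If a hypergraph has edges of size at most $z$, degrees at most $M$, and codegrees at most $\delta M$, then its edges can be properly colored with at most $(1+\xi)M$ colors.
\end{theorem}

Repeated edges may be allowed here, since they can be made distinct by adding a new vertex to each edge. In our application the vertices will be arcs on a number of circles, and the useful arcs on any one circle have to be disjoint. We will designate them at random beforehand, which leads to the next lemma.

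\begin{lemma}\label{lem:round}
For every positive integer $z$ and every $0<\zeta<1$ there is a $\delta>0$ with the following property. Let $V$ be a finite set partitioned into classes, called \emph{sites}. Let $E$ be a finite family of subsets of $V$, repetitions allowed, with weights $x_e\ge0$, and write $\deg u=\sum_{e\ni u}x_e$. Suppose that
\begin{enumerate}[\rm(a)]
\item every edge has at most $z$ vertices, and at most one in each site;
\item for any two distinct sites, the edges meeting both have total weight at most $\delta$.
\end{enumerate}
Let $P$ be a random subset of $V$ whose intersections with the sites are independent, and put $\pi(u)=\Pr[u\in P]$. Then there is a random subfamily $F\subset E$, coupled with $P$, such that for all $e\in E$ and $u\in V$
\[
\Pr[e\in F]\le x_e\qquad\text{and}\qquad
\Pr\Big[u\in P\cap\bigcup F\Big]\ge\min\{\pi(u),\deg u\}-\zeta .
\]
\end{lemma}

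\begin{proof}
Given numbers $c_u\in[0,1]$, we can \emph{thin} a weighted hypergraph by replacing each edge $e$ with all of its subsets $e'$, where $e'$ has weight $x_e\prod_{u\in e'}c_u\prod_{u\in e\setminus e'}(1-c_u)$. This multiplies $\deg u$ by $c_u$ and preserves (a) and (b), and the weights of the subsets of $e$ add up to $x_e$. A random family of thinned edges yields a random family of original edges, namely those from which they came. The required bound at $u$ is trivial if $\pi(u)<\zeta$. After thinning and deleting edges of weight zero, we may therefore assume that $\deg u\le\pi(u)$ for all $u$, and that $\pi(u)\ge\zeta$ whenever $u$ lies in an edge.

Put $y_e=x_e/\prod_{u\in e}\pi(u)$ if $e\subset P$, and $y_e=0$ otherwise. Then $\E y_e=x_e$ and $y_e\le\zeta^{-z}x_e$. Let $Y_u=\sum_{e\ni u}y_e$. Fix a vertex $u$ that lies in an edge, and condition on $u\in P$. The conditional mean of $Y_u$ is $\deg u/\pi(u)\le1$. For $e,e'\ni u$ the variables $y_e$ and $y_{e'}$ are conditionally independent, unless $e$ and $e'$ both meet some site other than that of $u$. So the conditional variance of $Y_u$ is at most
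\[
\zeta^{-2z}\sum_{e\ni u}x_e\cdot z\delta\le\zeta^{-2z}z\delta .
\]
For small $\delta$ this is at most $\zeta^2/9$, and then
\begin{equation}\label{eq:cond}
\E\big[\min\{1,Y_u\}\mid u\in P\big]\ge\frac{\deg u}{\pi(u)}-\frac{\zeta}{3}.
\end{equation}

Now fix an outcome of $P$. Thin the hypergraph with weights $y_e$ so that each vertex $u$ has degree $\min\{1,Y_u\}$. For a large integer $M$, replace each nonempty edge of weight $y$ by $\lfloor My\rfloor$ copies. The result has degrees at most $M$ and codegrees at most $\zeta^{-z}\delta M$. If $\delta$ is small enough, Theorem~\ref{thm:kahn} gives a proper coloring with $\lfloor(1+\zeta/3)M\rfloor$ colors. Choose a color uniformly at random, and let $F$ consist of the edges of $E$ from which the edges of this color came. Then $\Pr[e\in F\mid P]\le y_e$. The edges through $u$ have distinct colors, so for large $M$
\[
\Pr\Big[u\in\bigcup F\;\Big|\;P\Big]\ge\min\{1,Y_u\}-\frac{2\zeta}{3}.
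\]
Taking expectations and using~\eqref{eq:cond} completes the proof.
\end{proof}

\section{A hierarchy of bundles}\label{sec:bundles}

Fix an integer $R\ge2$ and a power of two $\gamma\ge2$. Consider a finite set $X=Z\times\Z_R$. We call its elements \emph{cells} and the sets $\{x\}\times\Z_R$ \emph{rows}. The group $\Z_R$ acts on $X$ by addition in the second coordinate. A \emph{bundle system} on $X$ is a nonempty, $\Z_R$-invariant family $\T$ of nonempty sets of cells, called \emph{bundles}, with three properties: all bundles have the same size, no bundle has two cells in one row, and all cells lie in equally many bundles. The \emph{orbit} $\{T+i: i\in\Z_R\}$ of a bundle $T$ thus consists of $R$ disjoint bundles that partition the rows met by $T$. For a function $g$ on $X$ and a nonempty set $Y\subset X$ we write $g(Y)$ for the mean of $g$ on~$Y$.

\begin{lemma}\label{lem:step}
Let $\T$ be a bundle system on $X$. There is an integer $D\ge\gamma$ such that, for every sufficiently large power of two $L$, the disjoint union $X'$ of $L^2$ copies of $X$ carries a bundle system $\T'$ with the following properties.
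\begin{enumerate}[\rm(a)]
\item Every member of $\T'$ is a union of $L$ bundles from distinct copies of $X$, and every bundle in a copy of $X$ is used in exactly $D$ members of $\T'$.
\item For two members of $\T'$ in different orbits, at most one copy of $X$ meets both.
\item For every $g\colon X'\to[0,1]$, a uniformly random $T\in\T'$ satisfies $\E|g(T)-g(X')|\le\gamma^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\FF$ be a field of order $L\ge\gamma|\T|^\gamma$, and put $X'=\FF^2\times X$. Choose a map $\chi\colon\FF\to[\gamma]$ with fibers of equal size, a set $A\subset\FF$ of size $\gamma|\T|^\gamma$, and a $\gamma$-to-one map $\phi\colon A\to\T^\gamma$. For $\alpha\in A$, $\beta\in\FF$, and $i\in\Z_R$ let
\[
T(\alpha,\beta,i)=\bigcup_{x\in\FF}\{(x,\alpha x+\beta)\}\times\big(\phi(\alpha)_{\chi(x)}+i\big).
\]
These sets are distinct and form a bundle system $\T'$, which satisfies (a) with $D=|A|R/|\T|$. The orbits correspond to the lines $y=\alpha x+\beta$, and (b) holds because two lines have at most one common point.

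For $\psi\in\T^\gamma$ define $g_\psi(x,y)=g(\{(x,y)\}\times\psi_{\chi(x)})$, and let $\bar g_\psi$ be its mean on $\FF^2$. Then $g(T(\alpha,\beta,i))$ is the mean of $g_\psi$ on the line $y=\alpha x+\beta$, where $\psi=\phi(\alpha)+i$. Choose $(\alpha,\beta,i)$ uniformly at random and condition on $\phi(\alpha)$ and $i$. This fixes $\psi$ and leaves a uniformly random line with one of $\gamma$ slopes. Functions of mean zero that are constant along lines of two different slopes are orthogonal. By Bessel's inequality $g(T)$ therefore has conditional variance at most $\operatorname{Var}(g_\psi)/\gamma\le1/(4\gamma)$, and its conditional mean is $\bar g_\psi$.

Finally, $\psi$ is uniformly distributed on $\T^\gamma$, so $\bar g_\psi$ is an average of $\gamma$ independent variables with values in $[0,1]$. Its variance is at most $1/(4\gamma)$. Its mean is $g(X')$, because all cells of $X$ lie in equally many bundles. Thus $\E(g(T)-g(X'))^2\le1/(2\gamma)$, which implies~(c).
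\end{proof}

Start with a single row $X_0$ and the system $\T_0$ of all singletons. Obtain $(X_k,\T_k)$ from $(X_{k-1},\T_{k-1})$ by Lemma~\ref{lem:step}, with parameters $D_k$ and $L_k$. It is important that $D_k$ is known before $L_k$ is chosen. Put
\[
t_k=L_1\cdots L_k,\qquad \Lambda_k=D_1\cdots D_k,\qquad t_0=\Lambda_0=1 .
\]
The members of $\T_k$ have $t_k$ cells, each cell lies in $\Lambda_k$ of them, and
\[
|X_k|=Rt_k^2,\qquad|\T_k|=Rt_k\Lambda_k .
\]
We call the copies of $X_j$ arising in this construction \emph{$j$-regions}, and their bundles \emph{$j$-bundles}. For $j\le k$, a $k$-bundle meets a $j$-region either in a $j$-bundle or not at all, and each $j$-bundle in $X_k$ lies in exactly $\Lambda_k/\Lambda_j$ of the $k$-bundles.

Let $B$ be a $(k-1)$-bundle and $T$ a $k$-bundle with a common cell $c$. We say that $B$ \emph{crosses $T$ at $c$} if $k=1$, or if $k\ge2$ and the $1$-bundles through $c$ contained in $B$ and in $T$ are different.

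\begin{lemma}\label{lem:cross}
\begin{enumerate}[\rm(a)]
\item If $c$ is a cell of a $k$-bundle $T$, then at least $(1-1/\gamma)\Lambda_{k-1}$ of the $(k-1)$-bundles cross $T$ at $c$.
\item A $(k-1)$-bundle crosses at most one member of any orbit of $k$-bundles, and at only one cell.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear for $k=1$. For $k\ge2$ the number in (a) is $\Lambda_{k-1}-\Lambda_{k-1}/D_1$. For (b), let $B$ cross $T$ at $c$, and let $u_j$ be the $j$-region containing $c$. For $1\le j\le k-1$ the $j$-bundles $B\cap u_j$ and $T\cap u_j$ are distinct and share the cell $c$, so they lie in different orbits. By Lemma~\ref{lem:step}(b), the only $(j-1)$-region that they both meet is $u_{j-1}$. Since $B\subset u_{k-1}$, it follows by descending induction that $u_0$ is the only row met by both $B$ and $T$. Hence $c$ is the only cell of $B$ in any member of the orbit of~$T$.
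\end{proof}

\section{An intersecting hypergraph of $d$-intervals}\label{sec:main}

Fix $\eps\le1/4$ such that $1/\eps$ is a power of two, and define
\begin{gather*}
m=\eps^{-2},\qquad C_k=\eps^{-2(m+1-k)}\quad(1\le k\le m),\qquad C=C_1,\qquad \eta=\frac1{8C},\qquad \rho=\frac{\eta}{C},\\
W=\frac1{\eps\rho},\qquad \gamma=\frac{4W^6}{\eta^2},\qquad \zeta=\frac{\eta}{W^2},\qquad R=W!,\qquad r=\rho R .
\end{gather*}
Then $W$ and $\gamma$ are powers of two, $r$ is an integer, and $m\le C_k\le C$. We construct $X_1,\dots,X_m$ as in Section~\ref{sec:bundles}. When $L_1,\dots,L_{k-1}$ have been chosen, $\Lambda_k$ is known. Define the integer
\[
q_k=\frac{\Lambda_k}{\eps\rho C_k},
\]
and let $G_k\ge q_k/\eta$ be a power of two. Let $\delta_k$ be given by Lemma~\ref{lem:round} for $\zeta$ and $z=t_{k-1}(\Lambda_k+m)$. Now choose $L_k$ so large that, with $\omega_k=2Cr/L_k$,
\begin{equation}\label{eq:L}
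3\omega_k\le\min\Big\{\delta_k,\frac{\eta}{t_{k-1}}\Big\},\qquad L_k\ge\frac{2r}{\eta^4},\qquad L_k\ge\frac{m\,2^{G_k}}{\eps}.
\end{equation}
In particular, $G_k$ and $1/\eps$ divide $t_k$. All of these quantities depend only on $\eps$.

Let $h$ be a large integer, and put
\[
d_0=rht_m,\qquad n=d_0^2,\qquad K_k=d_0/t_k .
\]
Let $X$ be the disjoint union of $rh^2$ copies of $X_m$. It has $K_k^2/r$ regions of level $k$. For each $k\in[m]$ we take $K_k$ \emph{labels of type $k$} and give one of them to each $k$-region, using every label exactly $K_k/r$ times. For a label $\ell$ of type $k$, let $\V_\ell$ be the set of regions labeled $\ell$, and call their union the \emph{territory} of $\ell$. It has $d_0t_k/\rho$ cells, and for $j<k$ the number of $j$-regions in it is
\[
U_{jk}=\frac{K_jt_k}{rt_j}.
\]

\begin{lemma}\label{lem:labels}
If $h$ is sufficiently large, the labels can be assigned so that the following holds for every $k$ and every label $\ell$ of type $k$.
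\begin{enumerate}[\rm(a)]
\item Let $1\le j<k$, let $\A\subset\V_\ell$, and let $\B$ be a set of labels of type $j$. The number of $j$-regions that lie in a member of $\A$ and have a label in $\B$ is at least
\[
\Big(\frac{|\A|}{|\V_\ell|}\cdot\frac{|\B|}{K_j}-\eta^2\Big)U_{jk}.
\]
\item No member of $\V_\ell$ contains four regions with the same label.
\item For any labels $\kappa,\kappa'$ of types less than $k$, equal or not, at most three $(k-1)$-regions in the territory of $\ell$ contain two distinct regions labeled $\kappa$ and $\kappa'$.
\end{enumerate}
\end{lemma}

Here a region is considered to contain itself.

\begin{proof}
Choose the assignment uniformly at random, independently for each type, and let $h\to\infty$. There are $O(h)$ labels and $O(h^2)$ regions. Fix $\ell$ and condition on the assignment of type $k$.

The number in (a) is hypergeometric, with at most $U_{jk}$ draws. By Hoeffding's inequality~\cite{hoeffding} it is too small with probability at most $\exp(-2\eta^4U_{jk})$. This is at most $e^{-4K_j}$, since $U_{jk}\ge K_jL_k/r\ge2K_j/\eta^4$. There are at most $4^{K_j}$ pairs $(\A,\B)$, so (a) fails for $\ell$ with probability exponentially small in $h$.

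For fixed $s$, the probability that $s$ prescribed distinct regions of levels less than $k$ receive prescribed labels is $O(h^{-s})$. Every region contains $O(1)$ regions, and the territory of $\ell$ contains $O(h)$ regions. Thus (b) fails for $\ell$ with probability $O(h\cdot h\cdot h^{-4})$, and (c) fails with probability $O(h^2\cdot h^4\cdot h^{-8})$. The sum over all $\ell$ is $O(1/h)$.
\end{proof}

Fix such an assignment. We add two kinds of cells outside $X$.
\begin{itemize}
\item Every label of type $k$ receives $\eps t_k$ \emph{home cells}.
\item For $k\in[m]$, the $k$-bundles in each $k$-region are split into groups of size $G_k$. For every $q_k$-element subset of a group we create a \emph{spare cell} of level $k$, and call it a spare cell of each bundle in that subset. So a $k$-bundle has at most $2^{G_k}$ spare cells.
\end{itemize}
Realize all cells as disjoint intervals of $(n+1)^2$ consecutive integers, the cells of each row being placed consecutively in the order $0,\dots,R-1$. Until the proof of Theorem~\ref{thm:main}, an interval means an interval of integers.

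A set $f\subset\Z$ \emph{fills} a cell if it contains all but at most $n$ of its integers, and \emph{touches} the cell if it contains more than $n$ of them. A set that fills a cell also touches it, and it meets every set that touches it. Suppose that we must avoid a set $S$ of at most $n$ integers. Then a cell $c$ can be filled with at most $1+|S\cap c|$ intervals. It can always be touched with a single interval, since one of its $n+1$ consecutive parts of length $n+1$ misses~$S$.

\begin{proposition}\label{prop:avoid}
Let $h$ be sufficiently large, and let $S$ be a set of at most $n$ integers. Then there are a label $\ell$, of some type $k$, and a union $f$ of at most $(1+11\eps)d_0$ intervals, contained in the cells and disjoint from $S$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The set $f$ fills a home cell of $\ell$.
\item For every $k$-bundle $T$ in the territory of $\ell$, the set $f$ fills a cell of $T$ or touches a spare cell of $T$.
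\item For every label $\kappa$ of type $j\le k$, either $f$ touches all home cells of $\kappa$, or there is a $j$-bundle $T$ in the territory of $\kappa$ such that $f$ touches all cells of $T$ and fills all spare cells of $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the label.} For a label $\ell$ of type $k$, let $s_\ell$ be the number of points of $S$ that lie in its territory, or in a spare cell of a bundle of level at most $k$ in its territory. Let $s'_\ell$ be the number of points of $S$ in its home cells. A point is counted by at most one $s_\ell$ of each type, or else by one $s'_\ell$. Hence
\[
\sum_\ell(s_\ell+ms'_\ell)\le mn=\sum_{k=1}^mK_k\,d_0t_k ,
\]
and we can fix a label $\ell$, of type $k$, with
\begin{equation}\label{eq:load}
s_\ell+ms'_\ell\le d_0t_k .
\end{equation}

\smallskip
\emph{Step 2: weights.} For $v\in\V_\ell$ let $\rho_v$ be the number of points of $S$ in $v$ divided by the number of cells in $v$. By~\eqref{eq:load} the mean of the $\rho_v$ is at most $\rho$. Call $v$ \emph{light} if $\rho_v\le C_k\rho$. At most a $1/C_k$ fraction of the members of $\V_\ell$ are not light. Put
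\[
a_v=\min\{\rho_v/\rho,\,C_k\}+\theta+\eps ,
\]
where $\theta\in[0,1]$ is chosen so that the mean of the $a_v$ is $1+\eps$. Note that $a_v\le2C_k$.

We refer to the $(k-1)$-bundles in the territory of $\ell$ as \emph{blocks}. A block $B\subset v$ receives the weight $x_B=\rho a_v/(t_k\Lambda_{k-1})$. For $0\le j<k$, every $j$-bundle $T\subset v$ and every $j$-region $u\subset v$ then satisfy
\begin{equation}\label{eq:weights}
\sum_{B\supset T}x_B=\frac{\rho a_v}{t_k\Lambda_j},\qquad
\sum_{B\cap u\neq\emptyset}x_B=\frac{ra_vt_j}{t_k}.
\end{equation}
In particular, the blocks in one $(k-1)$-region have total weight at most $\omega_k$. Summing the first identity over all cells of the territory, with $j=0$, gives
\begin{equation}\label{eq:total}
\sum_Bx_Bt_{k-1}=(1+\eps)d_0 .
\end{equation}

\smallskip
\emph{Step 3: rounding.} Divide each row into $R/W$ \emph{windows} of $W$ consecutive cells. A cell is \emph{free} if it misses $S$, and a \emph{run} is a maximal set of consecutive free cells within a window. Let $v$ be light, so that $\rho_v\le\eta$. For $s\in[W]$ let $g_s$ be the indicator function of the first cells of the runs of length $s$, and put
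\[
\mu_s=g_s(v),\qquad\sigma_v=\sum_ss^2\mu_s .
\]
Counting runs and free cells gives $\sum_s\mu_s\le\rho_v+1/W\le\rho a_v$ and $\sum_ss\mu_s\ge1-\eta$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sigma}
\rho a_v\sigma_v\ge(1-\eta)^2 .
\end{equation}
Also $\sigma_v\ge\sum_ss\mu_s\ge1/2$.

For a $k$-bundle $T\subset v$ and $s\in[W]$ define the \emph{arc} $I(T,s)=\{T,T+1,\dots,T+s-1\}$. A block $B$ \emph{serves} this arc if, for some $0\le i<s$, it crosses $T+i$ at a cell $c+i$, where $c\in T$ is the first cell of a run of length $s$. In that case this run contains a cell of $B$ and a cell of every bundle in the arc. By Lemma~\ref{lem:cross}(b) a block serves at most one arc in each orbit, and in only one way.

We apply Lemma~\ref{lem:round} with two kinds of sites. Each orbit of $k$-bundles in a light region gives the site consisting of its arcs, and each label of type less than $k$ is a site by itself. A block $B$ gives an edge of weight $x_B$. This edge consists of the arcs that $B$ serves and the labels of the regions of levels $1,\dots,k-1$ that $B$ meets. It has at most $t_{k-1}(\Lambda_k+m)$ vertices. The blocks whose edges meet two given sites lie in at most three $(k-1)$-regions. This follows from Lemma~\ref{lem:step}(b) for two orbits, from Lemma~\ref{lem:labels}(b) for an orbit and a label, and from Lemma~\ref{lem:labels}(c) for two labels. Their total weight is therefore at most $3\omega_k\le\delta_k$.

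The random set $P$ contains all labels of type less than $k$. Independently for each orbit in a light region $v$, choose $s\in[W]$ with probability $s^2\mu_s/\sigma_v$. Since $s$ divides $R$, there are exactly $s$ partitions of the orbit into arcs of length $s$. Choose one uniformly at random, and put its arcs in $P$. Thus the arcs in $P$ are pairwise disjoint, and
\[
\pi(I(T,s))=\frac{s\mu_s}{\sigma_v}.
\]
Let $F$ be the random set of blocks given by Lemma~\ref{lem:round}. Call a $k$-bundle \emph{hit} if it lies in an arc served by a block of $F$. Call a label of type less than $k$ \emph{reached} if a block of $F$ meets a region with that label.

\smallskip
\emph{Step 4: most bundles are hit.} Let $v$ be light, and let $T\subset v$ be a $k$-bundle. It contains $t_kg_s(T)$ first cells of runs of length $s$. By Lemma~\ref{lem:cross} and~\eqref{eq:sigma},
\[
\deg I(T,s)\ge t_kg_s(T)\cdot s\cdot\Big(1-\frac1\gamma\Big)\Lambda_{k-1}\cdot\frac{\rho a_v}{t_k\Lambda_{k-1}}
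\ge(1-3\eta)\,\frac{s\,g_s(T)}{\sigma_v}.
\]
So the probability that $I(T,s)$ belongs to $P$ and is served by a block of $F$ is at least
\[
(1-3\eta)\,\frac{s}{\sigma_v}\min\{\mu_s,g_s(T)\}-\zeta .
\]
By Lemma~\ref{lem:step}(c), the mean of $\min\{\mu_s,g_s(T)\}$ over the $k$-bundles $T\subset v$ is at least $\mu_s-\gamma^{-1/2}$. As the arcs in $P$ are disjoint, the expected fraction of the $k$-bundles in $v$ that are hit is at least
\begin{equation}\label{eq:hit}
\sum_{s=1}^Ws\Big((1-3\eta)\frac{s}{\sigma_v}\big(\mu_s-\gamma^{-1/2}\big)-\zeta\Big)
\ge1-3\eta-2W^3\gamma^{-1/2}-W^2\zeta=1-5\eta .
\end{equation}

\smallskip
\emph{Step 5: most labels are reached.} Fix $1\le j<k$. For a $j$-region $u$ in the territory of $\ell$, let $v(u)\in\V_\ell$ be the region containing it. For a label $\kappa$ of type $j$ put
\[
b(\kappa)=\frac{K_j}{U_{jk}}\sum_{u}a_{v(u)},
\]
where $u$ ranges over the regions labeled $\kappa$ in the territory of $\ell$. By~\eqref{eq:weights}, $b(\kappa)$ is the total weight of the blocks, each counted once for every such region that it meets. By Lemma~\ref{lem:labels}(c) the blocks counted more than once have total weight at most $3\omega_k$, and none is counted more than $t_{k-1}$ times. Thus~\eqref{eq:L} gives $\deg\kappa\ge b(\kappa)-\eta$.

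Let $\B$ be the set of labels $\kappa$ of type $j$ with $b(\kappa)<1$. Apply Lemma~\ref{lem:labels}(a) to $\B$ and $\A=\{v\in\V_\ell:a_v>y\}$, and integrate over $y\in[0,2C]$. This yields
\[
\sum_{\kappa\in\B}b(\kappa)\ge(1+\eps)|\B|-2C\eta^2K_j\ge|\B|-\eta K_j .
\]
The label $\kappa$ is reached with probability at least $\min\{1,\deg\kappa\}-\zeta$. Hence the expected number of labels of type $j$ that are not reached is at most $(2\eta+\zeta)K_j\le3\eta K_j$.

\smallskip
\emph{Step 6: the set $f$.} We assemble $f$ from five parts, all avoiding $S$, and bound the expected number of intervals in each.

(1) For every cell $c$ of a block in $F$, take the run containing $c$ if $c$ is free, and an interval touching $c$ otherwise. This touches all cells of all blocks in $F$, and it fills a cell of every $k$-bundle that is hit. By~\eqref{eq:total} the expected number of intervals is at most $(1+\eps)d_0$.

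(2) For $1\le j<k$, fill all spare cells of all $j$-bundles contained in blocks of $F$. By~\eqref{eq:L} each block accounts for at most $\sum_{j=1}^{k-1}2^{G_j}t_{k-1}/t_j\le\eps t_{k-1}$ cells. So by~\eqref{eq:total} the expected number of these cells is at most $2\eps d_0$. By~\eqref{eq:weights}, a given spare cell of level $j$ belonging to bundles in $v\in\V_\ell$ is used with probability at most
\[
q_j\cdot\frac{\rho a_v}{t_k\Lambda_j}=\frac{a_v}{\eps C_jt_k}\le\frac{2\eps}{t_k},
\]
because $a_v\le2C_k\le2\eps^2C_j$. By~\eqref{eq:load} the expected number of points of $S$ in the cells used is at most $2\eps d_0$. This part therefore takes at most $4\eps d_0$ intervals in expectation.

(3) The territory of $\ell$ contains $N=d_0\Lambda_k/\rho=\eps C_kq_kd_0$ bundles of level $k$, in $N/G_k$ groups. By~\eqref{eq:hit} the expected number of those that are not hit is at most $(1/C_k+5\eta)N$. If $p$ bundles of a group are not hit, cover them by $\lceil p/q_k\rceil$ subsets of the group of size $q_k$, and touch the corresponding spare cells. The expected number of intervals is at most
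\[
\Big(\frac1{C_k}+5\eta\Big)\frac{N}{q_k}+\frac{N}{G_k}\le(1+6\eta C_k)\,\eps d_0\le2\eps d_0 .
\]

(4) Touch all home cells of all labels of type $k$, and of all labels of smaller type that are not reached. The labels of any one type have $\eps d_0$ home cells in total. By Step~5 the expected number of intervals is at most $\eps d_0+3m\eta\,\eps d_0\le2\eps d_0$.

(5) By~\eqref{eq:load}, one of the $\eps t_k$ home cells of $\ell$ contains at most $d_0/(m\eps)=\eps d_0$ points of $S$. Fill it with at most $1+\eps d_0$ intervals.

Property (i) follows from (5), and (ii) follows from (1) and (3). If a label $\kappa$ of type $j<k$ is reached, then a block of $F$ meets a region labeled $\kappa$ in a $j$-bundle. By (1) and (2) this bundle is as required in (iii). All other labels of type at most $k$ are handled by (4). The expected total number of intervals is at most $(1+10\eps)d_0+1$. For large $h$, some outcome thus uses at most $(1+11\eps)d_0$ intervals.
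\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every set $S$ of at most $n$ integers choose a set $f$ as in Proposition~\ref{prop:avoid}. Only finitely many different sets arise. Let $f$ and $f'$ be two of them, with labels $\kappa$ and $\ell$ of types $j\le k$, and apply (iii) to $f'$ and $\kappa$. If $f'$ touches all home cells of $\kappa$, then it meets $f$ by (i). Otherwise there is a $j$-bundle $T$ in the territory of $\kappa$ such that $f'$ touches all cells of $T$ and fills all spare cells of $T$. By (ii), $f$ fills a cell of $T$ or touches a spare cell of $T$. In either case $f\cap f'\neq\emptyset$.

Replace each interval $\{a,\dots,b\}$ by the real interval $[a,b+\frac12]$, and let $H$ be the resulting family. It is intersecting, and its edges have at most $(1+11\eps)d_0$ components. Any $n$ real numbers miss the edge chosen for the set of their integer parts, so $\tau(H)>d_0^2$.

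Given a large $d$, take the largest $h$ with $(1+11\eps)rt_mh\le d$. Since $rt_m$ depends only on $\eps$, we obtain an intersecting family of $d$-intervals with $\tau(H)\ge\big((1+11\eps)^{-2}-o(1)\big)d^2$. As $\eps$ can be arbitrarily small, the theorem follows.
\end{proof}

\begin{remark}
The values of $d$ for which this proof works are at least of tower type in $1/\eps$. The edges that we construct are not \emph{separated}, that is, their components do not lie one each on $d$ prescribed lines: filling a spare cell or a home cell may place many components in it. We do not know whether Kaiser's factor $d^2-d$ for separated $d$-intervals is asymptotically sharp.
\end{remark}

\section{A weighted $d$-interval theorem}\label{sec:weighted}

As in~\cite{AKZ}, we reduce Theorem~\ref{thm:weighted} to a statement about balanced families of discrete $d$-intervals. There every set of the family is charged the same factor $2d$. We will charge a set with $s$ elements only $\min\{s,2d\}$. The factor $2d$ comes from counting endpoints, as in~\cite{alon}.

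\begin{lemma}\label{lem:discrete}
Let $T_1,\dots,T_p$ be nonempty sets of integers, each a union of at most $d$ intervals, with real weights $w_i\ge0$. Let $y_i\ge0$ satisfy $\sum_{i:\,j\in T_i}y_i\le1$ for every integer $j$. Then there is a set $M\subset[p]$ such that the $T_i$ with $i\in M$ are pairwise disjoint and
\[
\sum_{i\in M}w_i\ge\sum_{i=1}^p\frac{y_iw_i}{c_i},\qquad\text{where }c_i=\min\{|T_i|,2d\}.
\]
\end{lemma}

\begin{proof}
Write $i\sim i'$ if $T_i\cap T_{i'}\ne\emptyset$, allowing $i=i'$. In that case one of the two sets contains the left endpoint of an interval of the other. Hence for every nonempty $J\subset[p]$
\[
\sum_{i,i'\in J,\ i\sim i'}y_iy_{i'}\le2d\sum_{i\in J}y_i ,
\]
and so some $i\in J$ satisfies $\sum_{i'\in J,\,i'\sim i}y_{i'}\le2d$. By repeatedly putting such an index last, we can order the sets of size at least $2d$ so that each satisfies $\sum_{i'\le i,\,i'\sim i}y_{i'}\le2d$. Let the remaining sets follow, in order of nonincreasing size. If $T_i$ is one of these, then $\sum_{i'\sim i}y_{i'}\le|T_i|=c_i$, and $c_{i'}\ge c_i$ for $i'\le i$. Thus for all $i$
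\[
\sum_{i'\le i,\ i'\sim i}\frac{y_{i'}}{c_{i'}}\le1 .
\]
We can therefore choose, one after another, measurable sets $Q_i\subset[0,1]$ of measure $y_i/c_i$ such that $Q_i\cap Q_{i'}=\emptyset$ whenever $i\sim i'$ and $i\neq i'$. For a uniformly random $t\in[0,1]$, the set $M=\{i:t\in Q_i\}$ has the required weight in expectation.
\end{proof}

To obtain a balanced family we use the degree argument by which Frick and Zerbib~\cite{FZ} prove Komiya's theorem, with a slightly different boundary condition.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Enlarging all components by a small amount does not change which subfamilies of $H$ have a common point, so it changes neither $\tau_w$ nor $\nu_w$. We may thus assume that all edges lie in $(0,1)$, and that for some $\delta>0$ any two intersecting edges, equal or not, share an interval of length $2\delta$. Put $k=\tau_w(H)-1$. The theorem is trivial unless $k\ge1$.

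Let $\Delta_k=\{x\in\R^{k+1}_{\ge0}:\sum_jx_j=1\}$. For $x\in\Delta_k$ and $0\le j\le k+1$ put $p_j(x)=x_1+\dots+x_j$. For $j\in[k+1]$ we call $[p_{j-1}(x),p_j(x)]$ the $j$-th \emph{gap}. Some edge $e_x$ contains fewer than $w(e_x)$ of the points $p_1(x),\dots,p_k(x)$, counted with multiplicity. Let $T_x\subset[k+1]$ be the set of indices of the gaps that meet $e_x$. A component containing $i$ of the points meets exactly $i+1$ consecutive gaps. So $T_x$ is a union of at most $d$ intervals, and
\begin{equation}\label{eq:w}
w(e_x)\ge\max\{1,\ |T_x|-d+1\}.
\end{equation}

Triangulate $\Delta_k$ so finely that each $p_j$ varies by less than $\delta$ on each simplex. Send each vertex $x$ of the triangulation to the barycenter of the face of $\Delta_k$ spanned by $T_x$, and extend affinely to a map $\Phi\colon\Delta_k\to\Delta_k$. We claim that $\Phi$ attains the barycenter $b$ of $\Delta_k$.

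For $x\in\partial\Delta_k$ choose adjacent indices $j,j'$ with $x_j=0<x_{j'}$. At every vertex $x'$ of the smallest simplex containing $x$, the $j$-th gap is a single point, which belongs to the $j'$-th gap. Hence $j\in T_{x'}$ implies $j'\in T_{x'}$, and it follows that $\Phi(x)_j\le\Phi(x)_{j'}$. So the segment from $x$ to $\Phi(x)$ can contain $b$ only if $\Phi(x)=b$. If $\Phi$ missed $b$, then the inclusion $\partial\Delta_k\to\Delta_k\setminus\{b\}$ would be homotopic to a map that extends over $\Delta_k$, which is impossible.

By the claim there are vertices $x^1,\dots,x^p$ of one simplex, with sets $T_i=T_{x^i}$ and edges $e_i=e_{x^i}$, and numbers $y_i\ge0$ such that $\sum_{i:\,j\in T_i}y_i=1$ for all $j\in[k+1]$. In particular, $\sum_iy_i|T_i|=k+1$. Suppose that $e_i$ and $e_{i'}$ intersect, and let $t$ be the midpoint of a common interval of length $2\delta$. Some gap, say the $j$-th, contains $t$ at $x^i$, and then the $j$-th gap at $x^{i'}$ comes within $\delta$ of $t$. So $j\in T_i\cap T_{i'}$. Disjoint sets $T_i$ therefore correspond to disjoint edges, and Lemma~\ref{lem:discrete} gives
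\[
\nu_w(H)\ge\sum_{i}\frac{y_i\,w(e_i)}{\min\{|T_i|,2d\}} .
\]

It remains to check that $d^2w(e_i)\ge s\min\{s,2d\}$, where $s=|T_i|$. This is clear for $s\le d$. For $s=d+u$ with $u>0$, we consider $u\le d$ and $u\ge d$ separately and find in both cases that $s\min\{s,2d\}\le d^2+3du$. Since $d\ge3$, this is at most $d^2(1+u)$, which is at most $d^2w(e_i)$ by~\eqref{eq:w}. We conclude that
\[
d^2\nu_w(H)\ge\sum_iy_i|T_i|=k+1=\tau_w(H).\qedhere
\]
\end{proof}

\end{document}
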